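\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newcommand{\dA}{\mathbb A}\newcommand{\dC}{\mathbb C}\newcommand{\dF}{\mathbb F}
\newcommand{\dQ}{\mathbb Q}\newcommand{\dZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}\newcommand{\sO}{\mathscr O}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\sfR}{\mathsf R}\newcommand{\sfT}{\mathsf T}
\newcommand{\rV}{\mathrm V}\newcommand{\lr}{\mathrm{lr}}\newcommand{\mnm}{\mathrm{min}}
\newcommand{\Ql}{\overline{\dQ}_\ell}\newcommand{\kb}{\bar k}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Wh}{Wh}\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\ad}{ad}
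\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Deformation without rigidity]{Deformation of conjugate self-dual Galois representations without rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liu, Tian, Xiao, Zhang and Zhu proved an R=T theorem, together with freeness of the Hecke module, for residual representations that are rigid. We remove rigidity from the equality R=T. For definite unitary groups we also remove it from the freeness statement, at all split places and at the inert places where the residual representation and the group are unramified. The free module is the Whittaker part of the space of automorphic forms. The main ingredient is Ihara's lemma for definite hermitian spaces at every non-Eisenstein maximal ideal, which we prove at split places, where it was conjectured by Clozel, Harris and Taylor, and at inert places.
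\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a CM extension $F/F^+$ and an integer $N\geq2$. The main theorem of Liu--Tian--Xiao--Zhang--Zhu \cite[Theorem~3.6.3]{LTXZZ} identifies a deformation ring of a conjugate self-dual residual representation $\bar r$ with a Hecke algebra, over which the cohomology of a unitary Shimura variety is free. It assumes that $\bar r$ is \emph{rigid}: wherever arbitrary ramification is allowed, every lifting has to be minimally ramified. This never holds at a split place with $\|v\|\equiv1$, or at an inert place with $\|v\|\equiv-1$, modulo the residual characteristic. In this article we study the same questions when non-minimal liftings exist.

In the notation of \cite[\S3.6]{LTXZZ}, the data are as follows.
\begin{itemize}
\item An odd prime $\ell$, an isomorphism $\dC\simeq\Ql$, a sufficiently large finite extension of $\dQ_\ell$ with integers $\sO$ and residue field $k=\sO/\lambda$, and a conjugate self-dual weight $\xi$. We assume that \textbf{(D0)} $\ell$ is unramified in $F$ and $\ell\geq b_\xi-a_\xi+2$, and that \textbf{(D1)} $\ell\geq2(N+1)$.
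\item A homomorphism $\bar r\colon\Gamma_{F^+}\to\mathscr G_N(k)$ with similitude character $\eta^N\epsilon_\ell^{1-N}$, such that \textbf{(D2)} $\bar r^\natural|_{\Gamma_{F(\zeta_\ell)}}$ is absolutely irreducible. Above $\ell$ it is regular Fontaine--Laffaille with weights in $[a_\xi,b_\xi]$.
\item Disjoint finite sets $\Sigma^+$ and $\Sigma^+_\lr$ of finite places of $F^+$ prime to $\ell$, such that $\Sigma^+$ contains $\Sigma^+_{\mathrm{bad}}$ and all places prime to $\ell$ where $\bar r$ ramifies. Each $v\in\Sigma^+_\lr$ is inert, satisfies $\ell\nmid\|v\|^2-1$, and has the pair $\{\|v\|^{-N},\|v\|^{2-N}\}$ exactly once among the eigenvalues of $\bar r^\natural(\phi_w)$, where $w\mid v$. The set $\Sigma^+_\lr$ is empty if $N$ is odd.
\item A hermitian space $\rV$ of rank $N$, nonsplit at $\Sigma^+_\lr$, and a neat level $K=\prod K_v$ that is special maximal at $\Sigma^+_\lr$ and is the stabilizer of a self-dual lattice outside $\Sigma^+\cup\Sigma^+_\lr$. Let $\fm$ be the maximal ideal attached to $\bar r$ in the spherical Hecke algebra away from $\Sigma^+$, $\Sigma^+_\lr$ and $\ell$. We keep hypothesis \textbf{(D4)} of \cite{LTXZZ}: at all levels contained in $K$, the cohomology of $\mathscr L_\xi\otimes k$ localized at $\fm$ lies in degree $d(\rV)=\dim\Sh(\rV,K)$. This is automatic when $d(\rV)\leq1$.
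\end{itemize}
Let $\sfR$ be the universal ring for deformations of $\bar r$ that are Fontaine--Laffaille above $\ell$, of type $\mathscr D^{\mathrm{ram}}$ at $\Sigma^+_\lr$, \emph{unrestricted} at $\Sigma^+$, and unramified elsewhere.

Choose a subset $S\subseteq\Sigma^+$ such that each $v\in S$ is
\begin{itemize}
\item either split in $F$, with no condition on $\bar r_v$ or on $\|v\|$;
\item or inert in $F$, with $\bar r_v$ unramified and $\rV_v$ split, and with no condition on the Frobenius element or on $\|v\|$.
\end{itemize}
Put
\[
H=\varinjlim_{K_S}\mathrm H^{d(\rV)}_{\text{\'et}}(\Sh(\rV,K^SK_S),\mathscr L_\xi)_\fm,
\]
and let $\sfT\subseteq\End_\sO(H)$ be the $\sO$-algebra generated by the spherical Hecke operators. For $v\in S$ we define in \S\ref{ss:whittaker} an idempotent $e_v$, attached to a nondegenerate character of a compact subgroup of order prime to $\ell$. At a split place it computes the Whittaker coinvariants. At an inert place it is given by the Gelfand--Graev character of a pro-$p$ Iwahori subgroup. Put $e_S=\prod_{v\in S}e_v$.

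\begin{theorem}\label{th:main}
Suppose that $H\neq0$, and that for $v\in\Sigma^+\setminus S$ every lifting of $\bar r_v$ is minimally ramified.
\begin{enumerate}
\item The natural map $\sfR\to\sfT$ is an isomorphism of reduced local complete intersections, finite and flat over $\sO$.
\item If $d(\rV)=0$, then $e_SH$ is a nonzero finite free $\sfT$-module.
\end{enumerate}
In (1), the condition at a place $v\in\Sigma^+\setminus S$ can be dropped if $\mathrm U(\rV_v)$ is quasi-split and $K_v$ is sufficiently small.
\end{theorem}

The rigid case is $S=\emptyset$. Some projector like $e_S$ is needed in (2), because the dimension of the invariants under a given level varies with the inertial type. We do not prove freeness beyond the rigid case for indefinite $\rV$, or at nonsplit places other than those allowed in $S$.

Part (1) follows by combining the local results of \cite{LTXZZ} with the method of B\"ockle and Khare--Wintenberger \cite{KW} and with Allen's theorem on adjoint Selmer groups \cite{All}. The substance of the article is (2), which rests on the next theorem. For definite $\rV$, let $\cA$ be the space of locally constant $\kb$-valued functions on $\mathrm U(\rV)(F^+)\backslash\mathrm U(\rV)(\dA^\infty_{F^+})$.

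\begin{theorem}\label{th:ihara}
Let $\rV$ be definite, $\ell$ any odd prime, $\fm$ any non-Eisenstein maximal ideal, and $v\nmid\ell$ a finite place of $F^+$.
\begin{enumerate}
\item If $v$ splits in $F$, then every irreducible $\GL_N(F^+_v)$-submodule of $\cA_\fm$ is generic.
\item Suppose that $v$ is inert, that $K_v$ is the stabilizer of a self-dual lattice, and that $\ell\geq2(N+1)$ is unramified in $F$. Then $e_v$ is injective on $\cA_\fm^{K_v}$.
\end{enumerate}
\end{theorem}

Part (1) is the conjecture of Clozel--Harris--Taylor \cite[Conjecture~B]{CHT} for groups defined by hermitian spaces. Our method does not apply to groups defined by division algebras. Non-minimal R=T theorems conditional on this conjecture appear in \cite{CHT,Sor}. In rank two, non-minimal freeness is due to Diamond \cite{Dia} and Manning--Shotton \cite{MS}. In higher rank, Yang \cite{Yang} proves Ihara's lemma for banal $\ell$ and cohomologically generic $\fm$, when Frobenius at $v$ is regular semisimple and $F^+_v\neq\dQ_p$ is unramified. He also raises the inert case. Boyer \cite{Boy} treats residually unramified split places in the banal and limit cases under further hypotheses, and obtains R=T at one banal place. The orthogonal analogue of \cite{LTXZZ}, due to Peng--Whitmore \cite{PW}, again assumes rigidity.

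To prove Theorem \ref{th:ihara} we restrict a form to $\mathrm U(N-1)$, in the spirit of Burger--Sarnak \cite{BS}, or multiply it by a theta function. Degeneracy at $v$ confines the parameters of the resulting form to a proper closed subset. A tame norm relation, of the kind used in \cite{LS}, extends that form to a family which leaves the subset. These families resemble the horizontal measures of \cite{KN}. The argument needs one other place at which the original form is generic. We dispense with this requirement by showing that a counterexample would deform in a family of bounded codimension.

Section \ref{s:prep} contains the local lemmas. Theorem \ref{th:ihara} is proved in Section \ref{s:ihara}, and Theorem \ref{th:main} in Section \ref{s:def}.

\subsubsection*{Notations and conventions}
\begin{itemize}
\item Unexplained notation is that of \cite{LTXZZ}. As there, we use the endoscopic classification for unitary groups \cite{KMSW}.
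\item Representations of $p$-adic groups are smooth, and $\ind$ is compact induction. For their modular theory we refer to \cite{Vig,Dat}. We write $P_n\subseteq\GL_n$ for the mirabolic subgroup, whose last row is $\mathbf e_n=(0,\dots,0,1)$.
\item For a $p$-adic field with residue field $\dF_q$, we identify the spherical Hecke algebra of $\GL_n$ over $\dZ[1/p]$ with $\dZ[1/p][a_1^{\pm1},\dots,a_n^{\pm1}]^{\mathfrak S_n}$, so that $q^{j(j-1)/2}T_j$ is the $j$th elementary symmetric function. Globally, the $a_i$ are the eigenvalues of geometric Frobenius.
\item We write $\dA^\infty$ for the finite ad\`eles of $F^+$, and we enlarge $\sO$ and $k$ when convenient.
\end{itemize}

\section{Preparation}\label{s:prep}

\subsection{Whittaker idempotents}\label{ss:whittaker}

In this subsection and the next, $L^+$ is a finite extension of $\dQ_p$, $p\neq\ell$, with uniformizer $\varpi$ and residue field $\dF_q$. In the \emph{split case}, $L=L^+$ and $G=\GL_N(L)$. In the \emph{inert case}, $L/L^+$ is unramified quadratic and $G\subseteq\GL_N(L)$ is the unitary group of the antidiagonal form.

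Let $K=G\cap\GL_N(O_L)$, with spherical Hecke algebra $\cH$. Let $B=TU$ and $B^-$ be the upper and lower triangular subgroups, and let $I_1\subseteq K$ be the preimage of $U(\dF_q)$. Put $d=\diag(\varpi^{N-1},\dots,\varpi,1)$, which normalizes $G$. Fix an unramified nondegenerate character $\psi$ of $U$, so that $u\mapsto\psi(d^{-1}ud)$ induces a nondegenerate character of $U(\dF_q)$. Define
\[
J=d^{-1}(I_1\cap P_N)d\quad\text{(split case)},\qquad J=d^{-1}I_1d\quad\text{(inert case)}.
\]
This is a pro-$p$ group, $J=(J\cap U)(J\cap B^-)$, and $J\cap B^-\subseteq K$. Let $\theta$ be the character of $J$ that equals $\psi$ on $J\cap U$ and is trivial on $J\cap B^-$. Let $e$ be the projector onto the $\theta$-eigenspace, and $e'$ the projector for $\theta^{-1}$. Write $\Wh(Y)=Y_{U,\psi}$. If $y\in Y^K$, then $ey$ is a twisted average of $y$ over $J\cap U$, so $y$ and $ey$ have the same image in $\Wh(Y)$.

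\begin{lem}\label{le:e}
Let the coefficient ring be a $\dZ[1/p,\mu_{p^\infty}]$-algebra.
\begin{enumerate}
\item In the split case, $eY\to\Wh(Y)$ is bijective for every $P_N$-module $Y$.
\item In the inert case, $eue=0$ for $u\in U\setminus J$, and $eY\to\Wh(Y)$ is injective for every $G$-module $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Conjugate $J$ and $\psi$ by $d$, so that $J$ becomes $I_1\cap P_N$ or $I_1$.

For (1), Fourier analysis on the unipotent radical $L^{N-1}$ of $P_N$ turns $Y$ into a $\GL_{N-1}(L)$-equivariant sheaf on row vectors. The $\theta$-eigenspace of $O_L^{N-1}$ is the space of sections over $\mathbf e_{N-1}+\varpi O_L^{N-1}$. The pro-$p$ Iwahori subgroup of $\GL_{N-1}(L)$ is transitive on this set, and the stabilizer of $\mathbf e_{N-1}$ is the group $J$ for $P_{N-1}$. So $eY$ is the analogous eigenspace in the stalk at $\mathbf e_{N-1}$, and we conclude by induction.

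For (2), write $u\in I_1tnI_1$, with $t\in T$ and $n\in K$ normalizing $T$, and suppose that $etne\neq0$. If $|\alpha(t)|>1$ for a simple root $\alpha$, then conjugation by $(tn)^{-1}$ takes $U_\alpha\cap K$ into the first congruence subgroup of $K$. As $\theta$ is nontrivial on the former group and trivial on the latter, this would give $etne=0$. Thus $|\alpha(t)|\leq1$ for all simple $\alpha$, and $I_1tnI_1\subseteq(U\cap K)tK$. The Iwasawa decomposition now gives $t\in K$, so $u\in U\cap K\subseteq I_1$.

If $y\in eY$ vanishes in $\Wh(Y)$, then its twisted average over a large compact subgroup of $U$ is zero. Applying $e$ to this average gives a power of $p$ times $y$. Hence $y=0$.
\end{proof}

\begin{lem}\label{le:adjoint}
In the inert case, give $I_1$ volume $1$. Let $\pi$ be an irreducible tempered complex representation with $\pi^K\neq0$. Then $e\pi$ is a line, on which $e\int_K\pi(\kappa)\,d\kappa$ acts by $p^sL(1,\pi,\Ad)^{-1}$, for an integer $s$ independent of $\pi$.
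\end{lem}

\begin{proof}
We have $\dim e\pi\leq1$ by Lemma \ref{le:e}. Take spherical vectors with $\langle y,y'\rangle=1$. The operator has trace $[K:I_1]\langle ey,y'\rangle$. The stable integral $\int_U\langle uy,y'\rangle\psi^{-1}(u)\,du$ is unchanged when $y,y'$ are replaced by $ey,e'y'$, so by Lemma \ref{le:e} it equals $\operatorname{vol}(J\cap U)\langle ey,y'\rangle$. By \cite[Proposition~2.14]{LM} it also equals
\[
\operatorname{vol}(K\cap U)\,q^{N^2}|G(\dF_q)|^{-1}L(1,\pi,\Ad)^{-1},
\]
which is nonzero since $\pi$ is tempered. Finally, $|G(\dF_q)|/[K:I_1]$ is a power of $p$.
\end{proof}

\begin{lem}\label{le:disc}
In the split case, suppose that $q\equiv1\bmod\ell$. If $Y$ is a $\kb[G]$-module with $eY=0$, then $\prod_{i\neq j}(a_i-a_j)\in\cH$ kills $Y^K$.
\end{lem}

\begin{proof}
On $B(\dF_q)$-fixed vectors of $\GL_N(\dF_q)$-modules, consider the following operator: sum over $U^-(\dF_q)$ against a nondegenerate character, then average over $U(\dF_q)$. It is an element of the finite Hecke algebra over $\dZ[1/p,\mu_p]$, with coefficient $1$ at the identity. In characteristic zero it kills every simple module except the one belonging to the Steinberg representation, which is the only generic representation with a $B(\dF_q)$-fixed vector. It therefore equals $\sum_w(-q)^{-\operatorname{length}(w)}T_w$.

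Since $eY=0$, this operator kills the Iwahori invariants of $Y$. As $q=1$ in $\kb$, the Iwahori--Hecke algebra is $\kb[X_1^{\pm1},\dots,X_N^{\pm1}]\rtimes\mathfrak S_N$. On $Y^K$ the group $\mathfrak S_N$ acts trivially, and the center acts as $\cH$ through $X_i\mapsto a_i$. For $y\in Y^K$, applying the operator to $X_1^{N-1}X_2^{N-2}\cdots X_{N-1}y$ gives $\prod_{i<j}(X_i-X_j)y=0$.
\end{proof}

\subsection{Restriction and norm relations}\label{ss:restriction}

In this subsection, we study $\pi\otimes\omega$ as a representation of a subgroup $G'\subseteq G$ of rank $N'$, in two situations.
\begin{itemize}
\item[(a)] $N'=N-1$ and $\omega$ is trivial. In the split case, $G'=\GL_{N-1}(L)\subseteq P_N$. In the inert case we require $N$ to be odd, and $G'$ is the stabilizer of the middle basis vector.
\item[(b)] $G'=G$ and $\omega$ is an unramified Weil representation. In the split case, $\omega=C_c^\infty(L^N)$ with $(g\Phi)(x)=\nu(\det g)\Phi(xg)$, for an unramified character $\nu$. In the inert case we require $N$ to be even.
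\end{itemize}
Primes denote the objects attached to $G'$. In the inert case $N'=2n$ is even, and we let $Z$ be the unipotent radical of the Siegel parabolic subgroup of $G'$, whose Levi factor is $\GL_n(L)$.

We call a $\kb[\GL_n(L)]$-module \emph{thin} if it has a finite filtration whose graded pieces are parabolically induced from modules $\tau\boxtimes\tau'$ of $\GL_m(L)\times\GL_{n-m}(L)$, where $1\leq m\leq n$ and $\varpi1_m$ acts locally finitely on $\tau$. The use of the mirabolic subgroup for classical groups in the next lemma goes back to \cite{GPSR}.

\begin{lem}\label{le:thin}
Let $\pi$ be a $\kb[G]$-module.
\begin{enumerate}
\item In the split case, $\pi\otimes\omega$ contains $\Wh(\pi)\otimes\ind_{U'}^{G'}\psi$.
\item Suppose that $\pi$ is admissible and $\Wh(\pi)=0$. Then $\pi\otimes\omega$ is thin in the split case, and $(\pi\otimes\omega)_Z$ is thin in the inert case.
\end{enumerate}
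\end{lem}

\begin{proof}
We ignore twists by characters. Let $X$ be either the restriction to $\GL_n(L)$ of a $P_{n+1}$-module $Y$, or $\ind_{P_n}^{\GL_n}Y$ for a $P_n$-module $Y$. The Bernstein--Zelevinsky filtration of $Y$ (\cite[\S3]{BZ}, \cite[III.1]{Vig}) filters $X$ by modules induced from $\tau_m\boxtimes\mathcal W_{n-m}$. Here $\mathcal W_j$ is the Gelfand--Graev representation of $\GL_j(L)$, and $\tau_m$ is the derivative of $Y$ that lives on $\GL_m(L)$. The piece with $m=0$ is a submodule, and $\tau_0=\Wh(Y)$. We apply this in four cases.
\begin{itemize}
\item Split, (a): take $Y=\pi|_{P_N}$.
\item Split, (b): the functions vanishing at $0$ give $\ind_{P_N}^G\pi$, and the quotient is $\pi$.
\item Inert, (a): the stabilizer in $G$ of a maximal isotropic subspace has a unipotent radical that is an extension of $L^n$ by $Z$. So $Y=\pi_Z$ is a $P_{n+1}$-module.
\item Inert, (b): in the Schr\"odinger model $C_c^\infty(L^n)$, the group $Z$ of hermitian matrices acts through multiplication by $\psi_0(xb\,{}^t\bar x)$, with $\psi_0$ unramified. The functions vanishing at $0$ give $\ind_{P_n}^{\GL_n}Y$, where $Y$ is the module of coinvariants of $\pi$ for the character $b\mapsto\psi_0(-b_{nn})$. The quotient is $\pi_Z$.
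\end{itemize}
In each case $\tau_0\simeq\Wh(\pi)$, because the character of $U$ that occurs is $T$-conjugate to $\psi$. For $m\geq1$, the module $\tau_m$ is a quotient of the Jacquet module of $\pi$ for the standard parabolic subgroup with first block $\GL_m(L)$. If $\pi$ is admissible, then so is this Jacquet module, and the central element $\varpi1_m$ acts on it locally finitely.
\end{proof}

\begin{lem}\label{le:twist}
Let $X$ be a thin and $\cS$ an admissible $\kb[\GL_n(L)]$-module, and let $c\neq0$ be an integer. Let $\GL_n(L)$ act on $\cS\otimes\kb[[t]]$ with the twist by $(1+t)^{c\val\det}$. Then every equivariant $\kb$-linear map $X\to\cS\otimes\kb[[t]]$ is zero.
\end{lem}

\begin{proof}
We may assume that $X$ is induced from $\tau\boxtimes\tau'$. By second adjointness \cite{Dat}, it suffices to consider maps $\tau\boxtimes\tau'\to\cS_1\otimes\kb[[t]]$, where $\cS_1$ is a Jacquet module of $\cS$. The element $z=\diag(\varpi1_m,1_{n-m})$ is locally finite on the source. On the target it acts by $z_1\otimes(1+t)^{cm}$, with $z_1$ invertible and locally finite. Since $(1+t)^{cm}$ is not constant, $z-\alpha$ is injective on the target for every $\alpha\in\kb$.
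\end{proof}

\begin{lem}\label{le:torsion}
In the inert case, let $\pi$ be an admissible $\kb[G]$-module generated by $K$-fixed $\cH$-eigenvectors that are killed by $e$. Then every $y\in(\pi\otimes\omega)^{K'}$ is killed by a nonzero element of $\cH'\otimes\kb$.
\end{lem}

\begin{proof}
Let $W$ be a Whittaker function of one of the generators. Then $W(1)=0$, and $W$ is supported on the sets $UtK$ with $t$ dominant. The Hecke operator of $KtK$, applied to $W$ and evaluated at $1$, gives a power of $p$ times $W(t)$, plus terms at smaller dominant elements. By induction $W=0$. Thus $\Wh(\pi)=0$, and $(\pi\otimes\omega)_Z$ is thin.

Let $\Lambda\simeq\dZ^n$ be the group of diagonal matrices in $\GL_n(L)$ with entries in $\varpi^\dZ$. By the geometric lemma, $(\pi\otimes\omega)_{U'}$ has a finite filtration such that some nontrivial element of $\Lambda$ acts locally finitely on each graded piece. It is therefore a torsion $\kb[\Lambda]$-module. The Iwahori--Hecke operators are invertible, so the Iwahori invariants of $\pi\otimes\omega$ inject into this Jacquet module, compatibly with Bernstein's subalgebra $\kb[\Lambda]$ up to a twist. Hence a nonzero element of that subalgebra kills $y$. The product of its Weyl conjugates is central, and acts on $y$ as a nonzero element of $\cH'\otimes\kb$.
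\end{proof}

The next lemma is a tame norm relation; compare \cite[\S4]{LS}.

\begin{lem}\label{le:norm}
In the split case, let $f$ be a $K$-fixed $\cH$-eigenvector in a $\kb[G]$-module $\pi$, with parameters $a_i$. Put $y=f$ and $c=q^{-1}$ in (a), and put $y=f\otimes\mathbf 1_{O_L^N}$ and $c=\nu(\varpi)$ in (b). Write $b_j$ for the variables of $\cH'$. Then
\[
\prod_{i,j}(1-ca_i/b_j)\cdot y=\sum_{\kappa\in K'/J'}\kappa\,\Xi(f),
\]
where $J'\subseteq K'$ is an open pro-$p$ subgroup and $\Xi(f)\in(\pi\otimes\omega)^{J'}$. Here $\Xi$ is a universal element of $\dZ[1/p][G/K]$ in (a), and of $\kb[G/K]\otimes\omega$ in (b).
\end{lem}

\begin{proof}
By twisting, we may assume that $\nu=1$. We prove the identity for the coset $f=K$ in $\dZ[1/p,\mu_p][G/K]$, with $\cH$ acting by endomorphisms. A linear retraction $\dZ[1/p,\mu_p]\to\dZ[1/p]$ then gives the lemma.

In (a), take $\Xi=ef$ and $J'=J\cap K'$. In (b), choose a principal congruence subgroup $K(\varpi^r)$, $r\geq1$, that fixes $ef$. Take $\Xi=ef\otimes\mathbf 1_{\mathbf e_N+\varpi^rO_L^N}$ and $J'=(J\cap K)K(\varpi^r)$. In both cases $U'\cap K'\subseteq J'$.

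By the Plancherel formula, it suffices to check the identity when $f=W_0$ is the normalized spherical Whittaker function of a tempered unramified complex representation $\pi$. Send $W$ to $W|_{G'}$ in (a), and $W\otimes\Phi$ to $g\mapsto W(g)\Phi(\mathbf e_Ng)$ in (b). This embeds $\pi\otimes\omega$ into the Whittaker functions on $G'$, because restriction to $P_N$ is injective on the Whittaker model \cite{BZ}.

The Kirillov model contains the $(J,\theta)$-eigenfunction supported on $UJ$ with value $1$ at $1$. By Lemma \ref{le:e}(1) this function is $eW_0|_{P_N}$. So $\Xi$ becomes the $J'$-invariant function supported on $U'J'$ with value $1$ at $1$. Its trace is the $K'$-invariant function $W_1$ supported on $U'K'$ with value $1$ at $1$.

Now integrate over $U'\backslash G'$ against the normalized spherical Whittaker function of the dual of the representation with parameters $b_j$. The function $W_1$ gives $1$. The function $y$ gives $\prod(1-ca_i/b_j)^{-1}$, by the unramified Rankin--Selberg computation \cite{JS}. Thus the two sides of the identity have the same integral, as a formal series in the $b_j^{-1}$. They are equal because Schur functions are linearly independent.
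\end{proof}

\subsection{Local multiplicities}

In this subsection, $v\nmid\ell$ is a finite place of $F^+$. For an RACSDC representation $\Pi$, put $m_v(\Pi)=\sum_\pi\dim\pi^{K_v}$, where $\pi$ runs over the packet of $\mathrm U(\rV_v)$ with base change $\Pi_v$. The packet is tempered \cite[Proposition~2.3.3]{LTXZZ}.

\begin{lem}\label{le:constant}
If the Galois representations of $\Pi$ and $\Pi'$ give points on the same geometrically irreducible component of the generic fiber of the lifting ring of $\bar r_v$, then $m_v(\Pi)=m_v(\Pi')$.
\end{lem}

\begin{proof}
Let $\varphi,\varphi'$ be the parameters of $\Pi_w,\Pi'_w$, where $w\mid v$. By \cite[Lemmas~1.3.2 and~1.3.4]{BLGGT}, they agree on $\mathrm I_{F_w}\times\mathrm{SL}_2$, and both points lie in the open subset $C$ of the component where the powers of the monodromy operator have maximal rank. If $v$ splits, then $\Pi_w$ and $\Pi'_w$ are induced from unramified twists of one discrete series representation, and the lemma follows.

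Otherwise write $\varphi=\varphi_0\oplus\varphi_1\oplus\varphi_1^{c\vee}$, where $\varphi_0$ is the sum of the conjugate self-dual irreducibles that occur with odd multiplicity, and likewise for $\varphi'$. We claim that $\varphi_0\simeq\varphi'_0$.

Fix a conjugate self-dual irreducible $\tau\boxtimes\mathrm{Sym}^a$, and let $f$ be the number of unramified characters that fix $\tau$. Its twists by unramified characters $\chi$ are parametrized by $z=\chi(\varpi)^f$. At each point of $C$, the values of $z$ that occur form a multiset of fixed size that is stable under inversion. So their product is $\pm1$. Up to a constant, this product is the determinant of Frobenius on the primitive part of $\Hom_{\mathrm I_{F_w}}(\tau,-)$ for the Jordan blocks of size $a+1$. It is therefore a regular function on $C$, hence constant. The size and the product determine the parities of the multiplicities of $z=1$ and $z=-1$, which proves the claim.

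We can now choose $\varphi_1$ and $\varphi_1'$ so that their irreducible summands differ by unramified twists. By \cite{KMSW}, the direct sum of the packet of $\varphi$ is parabolically induced from the representation with parameter $\varphi_1$ and the direct sum of the packet of $\varphi_0$; it is zero if $\mathrm U(\rV_v)$ has no such Levi subgroup. Its restriction to $K_v$ does not change under these twists.
\end{proof}

\section{Ihara's lemma}\label{s:ihara}

In this section $\rV$ is definite, $G=\mathrm U(\rV)$, $G_v=G(F_v^+)$, and $\ell$ is any odd prime. We identify a split place of $F^+$ with a chosen place of $F$ above it.

An automorphic representation of a definite unitary group has a semisimple Galois representation, compatible with it up to semisimplification at all split places prime to $\ell$. This follows from base change (\cite[Corollaire~5.3]{Lab}, \cite{Shin}) and \cite[Proposition~2.3.3]{LTXZZ}. If the Galois representation is irreducible, then the base change is RACSDC.

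By an \emph{eigenform} we mean an eigenvector for the spherical Hecke operators at almost all split places. We have $\cA=\bigoplus\cA_\fm$, the sum being over such systems of eigenvalues. We fix an $\fm$ that is \emph{non-Eisenstein}, meaning that its representation $\bar\rho_\fm\colon\Gamma_F\to\GL_N(\kb)$ is irreducible. At each level, $\bar\rho_\fm$ lifts to the localized Hecke algebra over $\sO$ by Carayol's theorem. By Chebotarev's theorem and local-global compatibility, this algebra is unchanged when finitely many places are omitted, and it contains the spherical operators at every inert place $v\nmid\ell$ of hyperspecial level. Indeed, these operators are generated by the coefficients of the characteristic polynomial of Frobenius.

\subsection{Auxiliary forms}\label{ss:aux}

In this subsection, we globalize the two situations of \S\ref{ss:restriction}. In each we obtain a definite unitary group $G'$, with space of forms $\cA'$, and a $G'(\dA^{\infty,\ell})$-equivariant map
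\[
\mathrm{res}\colon\cA\otimes\omega\to\cA'.
\]
Fix $v$ as in Theorem \ref{th:ihara}. We use (b) if $v$ is inert and $N$ is even, and (a) otherwise.

In (a), $G'$ is the stabilizer of a nonzero vector of $\rV$, and $\mathrm{res}$ is restriction of functions. If $v$ is inert, we take the vector in the given lattice at $v$ and of unit norm there.

In (b), $G'=G$ and $\mathrm{res}(f\otimes\phi)=f\cdot\Theta(\phi)$, where $\Theta$ is defined as follows. Multiply the hermitian form by a purely imaginary element of $F$ and take the trace to $\dQ$, in such a way that the given lattice at $v$ remains self-dual. The Weil representation of this symplectic space is restricted to the ad\`elic points of $G$ by means of a Hecke character $\mu$ of $F$ extending $\eta$ \cite{GR}. We take $\mu$ unramified at $v$, with the infinity type for which the Gaussian is fixed by $G(F^+\otimes\mathbb R)$. Choose a self-dual $\dZ$-lattice, and use the Gaussian at infinity and the standard Schwartz function at $\ell$. A Schwartz function $\phi$ away from $\ell$ then gives a theta series $\Theta(\phi)$ on $G(F^+)\backslash G(\dA^\infty)$, whose level at $\ell$ is independent of $\phi$. We have $\Theta(\phi)(g)=\vartheta(g\phi)$ for $g\in G(\dA^{\infty,\ell})$, where $\vartheta(\phi)=\Theta(\phi)(1)$.

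The Gaussian and the lattice determine an abelian variety $A$ with a symmetric line bundle $\mathcal L$ of degree one. It is isogenous to a power of a CM abelian variety, so it has good reduction over $\overline\dZ_\ell$. By \cite{MNN}, the space of the $\phi$ is $\varinjlim_{\ell\nmid n}\mathrm H^0(A,[n]^*\mathcal L)$ as a module for the Heisenberg group, and $\vartheta$ is evaluation at the origin. By the Stone--von Neumann theorem, after one rescaling the integral sections are the $\overline\dZ_\ell$-valued Schwartz functions. This lattice is stable under $G(\dA^{\infty,\ell})$. By weak approximation at $\ell$, it gives integral forms $\Theta(\phi)$.

From now on $\omega=\bigotimes'_{u\nmid\ell}\omega_u$, $\vartheta$ and $\Theta$ denote the reductions to $\kb$. The torsion points of order a power of any one prime other than $\ell$ are Zariski dense in the special fiber of $A$. Hence:
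\begin{itemize}
\item[($*$)] if $0\neq\phi\in\omega$, then $\vartheta(h\phi)\neq0$ for some element $h$ of the Heisenberg group, which may be taken trivial at any given finite set of places.
\end{itemize}
At almost all split places $\omega_u$ is as in \S\ref{ss:restriction}. The local characters $\nu$ come from the algebraic Hecke character $\mu|\cdot|^{1/2}$, hence from one character $\nu\colon\Gamma_F\to\kb^\times$. In (a) we put $\nu=1$.

\begin{lem}\label{le:seed}
Let $u\neq v$ be a split place prime to $\ell$ at which $\bar\rho_\fm$ is unramified and $\omega_u$ is as in \S\ref{ss:restriction}. Let $\cD\subseteq\cA_\fm$ be stable under $G(\dA^{\infty,v})$, with $e_u\cD\neq0$. Then there exist $y=\sum f_i\otimes\phi_i$, with eigenforms $f_i\in\cD$ and with $\phi_i\in\omega$ spherical at $v$, and a maximal ideal $\fn$ with $\mathrm{res}(y)_\fn\neq0$, such that
\begin{enumerate}
\item $\bar\rho_\fn$ is irreducible on the inertia group at $u$;
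\item some element $\sigma_0$ of the wild inertia group at $u$ acts in $\bar\rho_\fn$ by a scalar of order greater than $N^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The Hecke operators away from $u$ commute with $e_u$, so we may replace $\cD$ by its subspace of eigenforms. On a pro-$p$ Iwahori subgroup $I'_1$ of $G'_u$, let $\beta$ be the product of an affine generic character with $\chi\circ\det$. Here $\chi$ is a character of $F_u^\times$ whose restriction to $1+\varpi_u^2O_{F_u}$ has order greater than $N^2$. After conjugating by a diagonal matrix, we may assume that $\beta=\psi$ on $I'_1\cap U'$. Then $\ind_{U'}^{G'_u}\psi$ contains a $\beta$-eigenvector, supported on $U'I_1'$. By Lemma \ref{le:thin}(1), there is a nonzero $\beta$-eigenvector $\sum f_i\otimes\phi_i$, with the $\phi_i$ linearly independent and spherical at $v$.

By weak approximation, there is $g\in G(\dA^{\infty,u,v})$ with $\phi=\sum f_i(g)\phi_i\neq0$. In (b), choose $h$ away from $u$ and $v$ as in ($*$); in (a), take $h=1$. Then $y=\sum gf_i\otimes h\phi_i$ satisfies $\mathrm{res}(y)(1)\neq0$. Choose $\fn$ with $\mathrm{res}(y)_\fn\neq0$.

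Since $I'_1$ has order prime to $\ell$, this form lifts to a $\beta$-eigenvector in characteristic zero. So $\fn$ arises from an automorphic representation whose component at $u$ is the twist by $\chi$ of a simple supercuspidal representation. The parameter of a simple supercuspidal representation has all slopes equal to $1/N'$ \cite{GrR}. Slopes are preserved by reduction modulo $\ell$, so the integrality of Swan conductors gives (1). The ramification group of upper index $2$ acts through $\chi$, which gives (2).
\end{proof}

\subsection{Degeneracy at split places}

In this subsection and the next, $v$ is split. Let $\cD\subseteq\cA_\fm$ be the largest $G_v$-submodule killed by $e_v$. It is stable under $G(\dA^\infty)$. By Lemma \ref{le:e}, Theorem \ref{th:ihara}(1) will follow from $\cD=0$.

\begin{proposition}\label{pr:transfer}
We have $e_u\cD=0$ for every split place $u\nmid\ell$ at which $\bar\rho_\fm$ is unramified.
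\end{proposition}

\begin{proof}
Suppose not, and take $y=f$, $\fn$ and $\sigma_0$ from Lemma \ref{le:seed}. We may assume that $f$ has values in the finite field $k$. Put $\pi=k[G_v]f$. Let $K'^v$ be a level of $G'$ away from $v$ that fixes $f$, and let $\cS$ be the admissible $k[G'_v]$-module of $k$-valued forms of that level. We shall construct a map that contradicts Lemma \ref{le:twist}.

Let $D$ be the norm one torus of $F/F^+$. Choose a finite set $\Sigma\ni v$ such that $D(\dA^\infty)=D(F^+)D_\Sigma C$, where $C$ is the maximal compact subgroup away from $\Sigma$. The group $E=D(F^+)\cap D_\Sigma C$ is a finitely generated subgroup of $F^\times$. Let $F_\infty$ be the field cut out by $\bar\rho_\fm$, $\bar\rho_\fn$ and $\mu_{\ell^\infty}$. The Kummer map $\Gamma_{F_\infty}\to\Hom(E,\dZ_\ell(1))$ has open image. So, after fixing a basis of $\dZ_\ell(1)$, some $\sigma_1\in\Gamma_{F_\infty}$ maps to $c\val_v$ for an integer $c\neq0$. The element $\sigma_0$ acts trivially on $\mu_{\ell^\infty}$, on the $\ell$-power roots of $E$, and in $\bar\rho_\fm$.

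For each $n\geq1$, Chebotarev's theorem applied to $\sigma_0\sigma_1$ gives a split place $w\notin\Sigma$, at which all the data are unramified, such that:
\begin{itemize}
\item $\|w\|\equiv1\bmod\ell^n$;
\item Frobenius at $w$ is trivial in $\bar\rho_\fm$, and is a nontrivial scalar in $\bar\rho_\fn$;
\item the power residue symbol $s\colon O_{F_w}^\times\to\dZ/\ell^n$ equals $c\val_v$ on $E$.
\end{itemize}
By the last property, the character $x\mapsto s(x_w)-c\val_v(x_v)$ of $D_\Sigma C$ descends to a character $\chi$ of $D(F^+)\backslash D(\dA^\infty)$. With $\Xi$ and $J'$ as in Lemma \ref{le:norm} at $w$, define
\[
\Psi_n\colon\pi\to\cS\otimes k[t]/(t^{\ell^n}),\qquad
\Psi_n(x)(g)=\sum_{\kappa\in K'_w/J'}(1+t)^{\chi(\det g\kappa)}\,\Xi(x)(g\kappa).
\]
For $\gamma\in G'_v$ we have $\Psi_n(\gamma x)=(1+t)^{c\val\det\gamma}\gamma\Psi_n(x)$. By Lemma \ref{le:norm},
\[
\Psi_n(f)\equiv\prod_{i,j}(1-a_i/b_j)\cdot\mathrm{res}(f)\mod t.
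\]
The Hecke operator on the right is invertible at $\fn$, by the second property of $w$. Hence $\Psi_n(f)\not\equiv0\bmod t$.

The set $\pi$ is countable, and $\cS$ is finite at each level. A subsequence of the $\Psi_n$ therefore converges to a nonzero map $\pi\to\cS\otimes k[[t]]$ with the same equivariance. But $\pi\otimes\kb$ is thin by Lemma \ref{le:thin}(2), which contradicts Lemma \ref{le:twist}.
\end{proof}

\subsection{Deformation of a degenerate submodule}

In this subsection, we prove that $\cD=0$. By Proposition \ref{pr:transfer} and Lemma \ref{le:disc}, this holds if some element of $\bar\rho_\fm(\Gamma_{F(\zeta_\ell)})$ has distinct eigenvalues. In general we find such an element after deforming $\bar\rho_\fm$.

Let $\mathcal E$ be the set of pairs $(\gamma,\alpha)$, where $\gamma\in\bar\rho_\fm(\Gamma_{F(\mu_{\ell^\infty})})$ is nonscalar of order prime to $\ell$ and $\alpha$ is an eigenvalue of $\gamma$. Let $\varepsilon_{\gamma,\alpha}$ be the projector onto the eigenspace.

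\begin{lem}\label{le:clifford}
The unital algebra generated by the $\varepsilon_{\gamma,\alpha}$ contains a matrix with distinct eigenvalues.
\end{lem}

\begin{proof}
This algebra is the span of the normal subgroup $\Gamma_0$ of $\Gamma=\bar\rho_\fm(\Gamma_F)$ generated by the elements of $\bar\rho_\fm(\Gamma_{F(\mu_{\ell^\infty})})$ of order prime to $\ell$. Every subgroup of $\Gamma/\Gamma_0$ has a normal $\ell$-subgroup with cyclic quotient. Such a group has trivial $\mathrm H^2(-,\kb^\times)$, and its irreducible representations over $\kb$ are characters. By Clifford theory, $\kb^N$ is semisimple and multiplicity free for $\Gamma_0$. The algebra is thus a full block diagonal matrix algebra.
\end{proof}

The next lemma is a variant of Serre's argument on minuscule weights \cite{Ser}.

\begin{lem}\label{le:minuscule}
Let $\varepsilon_i$ be idempotent $N\times N$ matrices over an algebraically closed field. Suppose that the unital algebra they generate contains a matrix with distinct eigenvalues. Then so does the algebraic group generated by the cocharacters $\mu_i(s)=1+(s-1)\varepsilon_i$.
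\end{lem}

\begin{proof}
The group is connected, and its composition factors on the standard module are pairwise nonisomorphic. Replace it by its image on the semisimplification, which is reductive, and conjugate each $\mu_i$ into one maximal torus. Let $\chi$ be the highest weight of a composition factor, and let $\beta$ be a root. Since the $\mu_i$ generate the group, there are an index $i$ and a Weyl element $w$ with $\langle w\beta,\mu_i\rangle\neq0$. The weights $w\chi$ and $ws_\beta\chi$ both pair with $\mu_i$ to $0$ or $1$. Hence $|\langle\chi,\beta^\vee\rangle|\leq1$.

So $\chi$ is minuscule, and the weights of the factor are the Weyl conjugates of $\chi$, each with multiplicity one. Distinct factors give disjoint Weyl orbits. The torus therefore has $N$ distinct weights.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ihara}(1)]
Suppose that $0\neq f\in\cD$, with values in $k$, and put $\pi=k[G_v]f$. Fix a level $K^v$ that fixes $f$, so small that $K^vK_v$ is neat for every $K_v$.

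\emph{Step 1: auxiliary levels.} Let $Q$ be a finite set of split places $w\neq v$ of hyperspecial level with $\|w\|\equiv1\bmod\ell$. Suppose that each $w$ carries a pair $(\gamma,\alpha)\in\mathcal E$ such that $\gamma$ is the image of a Frobenius element at $w$. Let $\Delta_Q=\prod\Delta_w$ be the product of the $\ell$-parts of the residual multiplicative groups. Then \cite[Propositions~5.9 and~5.12]{Tho}, used as in \cite[\S3.6]{LTXZZ}, give a $G_v$-stable direct summand $\cS_Q$ of the $\sO$-valued forms of level $K_1(Q)^v$ localized at $\fm$, such that:
\begin{itemize}
\item $\cS_Q$ is free over $\sO[\Delta_Q]$ at each level at $v$, and $\cS_Q^{\Delta_Q}\simeq\cS_\emptyset$ as $G_v$-modules;
\item in the Galois representation over the Hecke algebra of $\cS_Q$, an element of inertia at $w$ acts by $1+(\delta_w-1)\varepsilon_w$, where $\delta_w$ generates $\Delta_w$ and $\varepsilon_w$ is an idempotent lifting $\varepsilon_{\gamma,\alpha}$.
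\end{itemize}
The module $\pi$ is finitely presented \cite{Dat}. So there are open pro-$p$ subgroups $C_1,C_2\subseteq G_v$ and an integer $s$ such that $\Hom_{G_v}(\pi,Y)$ is, functorially in $Y$, the kernel of a map $Y^{C_1}\to(Y^{C_2})^s$. The $k$-dual $E_Q$ of $\Hom_{G_v}(\pi,\cS_Q/\lambda)$ thus has a presentation
\begin{equation}\label{eq:pres}
k[\Delta_Q]^a\to k[\Delta_Q]^b\to E_Q\to0,
\end{equation}
in which \emph{$a$ and $b$ do not depend on $Q$}. Its module of $\Delta_Q$-coinvariants is $E_\emptyset\neq0$.

Every map from $\pi$ to $\cS_Q/\lambda$ has image in $\cD$. By Proposition \ref{pr:transfer}, Lemma \ref{le:disc} and Chebotarev's theorem, the discriminant of the characteristic polynomial of every element of $\Gamma_{F(\zeta_\ell)}$ kills $E_Q$.

\emph{Step 2: passage to the limit.} Put $I=\mathcal E\times\{0,\dots,a\}$ and $\Lambda=k[[t_i]]_{i\in I}$. For each $n$, choose $Q_n=\{w_{n,i}\}_{i\in I}$ with $\|w_{n,i}\|\equiv1\bmod\ell^n$, where $w_{n,i}$ carries the pair given by $i$. Sending $1+t_i$ to $\delta_{w_{n,i}}$ identifies $k[\Delta_{Q_n}]$ with $\Lambda/\mathfrak b_n$, and the ideals $\mathfrak b_n$ tend to $0$.

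Lift the matrix in \eqref{eq:pres} to a matrix $\Phi_n$ over $\Lambda$. Lift the action on $E_{Q_n}$ of each entry of each $\varepsilon_{w_{n,i}}$ to an endomorphism of $\Lambda^b$. Since $\Lambda$ is compact, we may assume that all these finitely many sequences converge. Let $E_\infty\neq0$ be the cokernel of $\lim\Phi_n$.

A relation of the form $X_n\equiv\Phi_nY_n\bmod\mathfrak b_n$, with $X_n$ convergent, passes to the limit, again by compactness. Hence the limits of the entries act on $E_\infty$, and they satisfy every polynomial identity over $\Lambda$ that holds on all the $E_{Q_n}$. They generate a finite commutative $\Lambda$-algebra $A\subseteq\End_\Lambda(E_\infty)$. Each of them has a single eigenvalue on $E_\infty\otimes_\Lambda k$, namely the corresponding entry of $\varepsilon_{\gamma,\alpha}$. So $A$ is local, and we obtain idempotents $\varepsilon_i\in\mathrm M_N(A)$ that lift the $\varepsilon_{\gamma,\alpha}$. The inertia groups at $Q_n$ lie in $\Gamma_{F(\zeta_\ell)}$, so every element of the group generated by the $1+t_i\varepsilon_i$ has discriminant zero.

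\emph{Step 3: the contradiction.} Lift a surjection $E_\infty\to k$ to a surjection $\Lambda^b\to\Lambda$. This shows that $E_\infty$ surjects onto the quotient of $\Lambda$ by $a$ elements of its maximal ideal. So its support contains a prime of height at most $a$, and this prime contains at most $a$ of the $t_i$. Let $\Omega$ be an algebraic closure of the residue field of a prime of $A$ above it.

For each $(\gamma,\alpha)$ we can choose one of its $a+1$ indices $i$ with $t_i\neq0$ in $\Omega$. Then $1+t_i$ has infinite order, so the powers of $1+t_i\varepsilon_i$ are Zariski dense in the torus $\{1+(s-1)\varepsilon_i\}$. The discriminant therefore vanishes on the algebraic group generated by these tori. On the other hand, Lemma \ref{le:clifford} shows that the chosen $\varepsilon_i$ generate an algebra containing a matrix whose discriminant is a unit of $A$. This contradicts Lemma \ref{le:minuscule}. Hence $\cD=0$.
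\end{proof}

\subsection{Degeneracy at inert places}

In this subsection, we prove Theorem \ref{th:ihara}(2). An inert place has no unramified twists, so we replace the family of Proposition \ref{pr:transfer} by a Taylor--Wiles system on $G'$.

\begin{proof}[Proof of Theorem \ref{th:ihara}(2)]
Let $\cD$ now be the kernel of $e_v$ on $\cA_\fm^{K_v}$, and suppose that $\cD\neq0$. By the preceding subsection, $e_u\cD\neq0$ for every split $u\nmid\ell$. Take $y$, $\fn$ and $\sigma_0$ from Lemma \ref{le:seed}. The eigenforms $f_i$ are also eigenvectors at $v$, so Lemma \ref{le:torsion} gives a nonzero $z\in\cH'_v\otimes k$ with $zy=0$. Let $K'$ be a neat level, hyperspecial at $v$, that fixes $\mathrm{res}(y)$. We choose it so that it fixes $y$ away from $\ell$, and fixes the $f_i$ and all theta series above $\ell$. Let $M$ be the module of $\sO$-valued forms of level $K'$, localized at $\fn$.

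By Lemma \ref{le:seed}(1), $\bar\rho_\fn$ is irreducible on $\Gamma_{F(\zeta_\ell)}$, so its image is adequate \cite[Remark~3.6.4]{LTXZZ}. Thus \cite[Proposition~4.4]{Tho}, as used in \cite[Lemma~3.6.6]{LTXZZ}, gives Taylor--Wiles sets $Q_n$ for $\fn$. The conditions on the Frobenius elements there involve only $\mu_{\ell^n}$, their eigenspaces, and the values of cocycles in $\ad\bar\rho_\fn(1)$. They are preserved by multiplication by $\sigma_0$, since $\sigma_0$ acts trivially on this module and topologically generates a group of order prime to $\ell$. Multiplication by $\sigma_0$ scales $\bar\rho_\fn$ by a root of unity of order greater than $N^2$, and does not change $\bar\rho_\fm$ or $\nu$. We may therefore arrange that, for every $w\in Q_n$, the operator $P_w=\prod(1-ca_i/b_j)$ of Lemma \ref{le:norm} is invertible at $\fn$.

Write $Q=Q_n$, and let $M_Q$ be the Taylor--Wiles module of level $K'_1(Q)$. It is free over $\sO[\Delta_Q]$, and the sum over $\Delta_Q$ identifies its coinvariants with $M_Q^{\Delta_Q}\simeq M$. By Lemma \ref{le:norm}, the nonzero form $\varphi=\prod_{w\in Q}P_w\cdot\mathrm{res}(y)_\fn$ is the trace from $\prod J'_w$ to $\prod K'_w$ of a form killed by $z$. The intersection of $K'_0(Q)$ with any conjugate of $\prod J'_w$ has order prime to $\ell$, and so lies in $K_1'(Q)$. Mackey's formula now gives
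\[
\varphi=\sum_{\delta\in\Delta_Q}\delta\varphi_1,\qquad z\varphi_1=0,
\]
for a form $\varphi_1$ of level $K'_1(Q)$. Projecting to $M_Q$, we see that $(M_Q/\lambda)[z]\to M/\lambda$ is nonzero. For each $n$, choose an element with nonzero image.

We patch the modules $M_{Q_n}$ together with these elements, as in \cite[\S6]{Tho}, using the following local lifting rings.
\begin{itemize}
\item At $v$, the unramified lifting ring $R_v$.
\item At the other bad places prime to $\ell$, the unrestricted rings. These and $R_v$ are flat of relative dimension $N'^2$ \cite[Proposition~3.4.12]{LTXZZ}.
\item At $u\mid\ell$, the potentially semistable ring of weights $0,\dots,N'-1$ and of the finitely many inertial types allowed by $K'_u$. It is flat of relative dimension $N'^2+[F^+_u:\dQ_\ell]N'(N'-1)/2$ \cite[\S3.3]{BG}.
\end{itemize}
These are the dimensions that occur in \cite[\S3.6]{LTXZZ}. We therefore obtain a maximal Cohen--Macaulay module $M_\infty$ over a ring $R_\infty=R_v\widehat\otimes R'$, with $R'$ flat over $\sO$, and a nonzero element of $M_\infty/\lambda$ killed by $z$.

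By local-global compatibility, $z$ acts through $R_v/\lambda$. This ring is a completed local ring of the smooth irreducible variety of possible Frobenius elements, on which $z$ is a nonzero regular function. Hence $\dim R_\infty/(\lambda,z)=\dim R_\infty-2$, and $(\lambda,z)$ is a regular sequence on $M_\infty$. This is a contradiction.
\end{proof}

\section{Deformation}\label{s:def}

We return to the setting of Theorem \ref{th:main}. Let $\sfR^\mnm$ be the quotient of $\sfR$ that classifies deformations minimally ramified at $S$. At an inert place of $S$ this means unramified. A \emph{point} is a $\Ql$-point.

\subsection{The R=T theorem}

In this subsection, we prove Theorem \ref{th:main}(1).

\begin{proposition}\label{pr:R}
The ring $\sfR$ is a reduced local complete intersection, finite and flat over $\sO$. Each of its points $x$ comes from an RACSDC representation $\Pi_x$ of weight $\xi$, and $\sfR^\mnm$ has a point. No condition at the places of $\Sigma^+\setminus S$ is needed.
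\end{proposition}

\begin{proof}
Choose a solvable totally real extension $L^+/F^+$, unramified above $\ell$ and linearly disjoint from the field cut out by $\bar r$ and $\mu_\ell$, such that all places above $\Sigma^+$, $\Sigma^+_\lr$ and $\ell$ split in $FL^+$. Since $H\neq0$, the restriction of $\bar r$ is automorphic of Fontaine--Laffaille weight. For each choice of components of the local lifting rings away from $\ell$, \cite[Theorem~4.4.1]{BLGGT} gives an automorphic lifting over $FL^+$ on those components. The corresponding deformation ring is then finite over $\sO$ by \cite[Theorem~2.3.2]{BLGGT}. There are finitely many choices, so the ring with no restriction at these places is finite. By \cite[Lemma~1.2.3]{BLGGT}, so is $\sfR$.

The local lifting rings defining $\sfR$ are complete intersections, by \cite[Propositions~3.2.7, 3.4.12 and~3.5.2]{LTXZZ}. Let $R^{\mathrm{loc}}$ be their completed tensor product. The framed deformation ring is a power series ring over $\sfR$, say in $j$ variables. By (D2) and the oddness of $\bar r$, it has a presentation
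\[
R^{\mathrm{loc}}[[Z_1,\dots,Z_g]]/(f_1,\dots,f_h),\qquad\dim R^{\mathrm{loc}}+g-h\geq1+j;
\]
see \cite[\S\S4.2 and~5.1]{BG}. Since $\sfR$ is finite, $(f_1,\dots,f_h,\lambda)$ is a regular sequence. Thus $\sfR$ is a flat complete intersection. The same argument applies to $\sfR^\mnm$, which therefore has a point.

Every point of $\sfR$ is automorphic by \cite[Theorem~4.2.1]{BLGGT}. Its weight is $\xi$, because $\bar r$ determines the Fontaine--Laffaille weights. The tangent space of $\sfR[1/\ell]$ at the point lies in the geometric adjoint Selmer group, which vanishes by \cite[Theorem~A]{All}. Hence $\sfR$ is reduced.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(1)]
The proof of \cite[Theorem~3.6.3]{LTXZZ} constructs compatible surjections from $\sfR$ to the Hecke algebras at finite level, and this step uses no condition at $\Sigma^+$. They give a surjection $\sfR\to\sfT$. By Proposition \ref{pr:R}, it remains to show that every $\Pi_x$ contributes to $H$.

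For $v\in(\Sigma^+\setminus S)\cup\Sigma^+_\lr$, the local deformation problem is a formally smooth irreducible component of the lifting ring. By Lemma \ref{le:constant}, the number
\[
m=\prod_{v\in(\Sigma^+\setminus S)\cup\Sigma^+_\lr}m_v(\Pi_x)
\]
does not depend on $x$. It is nonzero since $H\neq0$. At $v\in S$ the packet is nonempty, since $\mathrm U(\rV_v)$ is quasi-split. At the other finite places $\Pi_x$ is unramified, so $m_v(\Pi_x)=1$. At infinity the packet consists of discrete series representations that have cohomology with coefficients $\xi$ in degree $d(\rV)$. As $\Pi_x$ is cuspidal, every member of its global packet is automorphic with multiplicity one \cite[Theorem~1.7.1]{KMSW}. It is tempered, hence cuspidal. So $\Pi_x$ contributes to $H$.

For the last assertion of the theorem, suppose that $\mathrm U(\rV_v)$ is quasi-split. There are finitely many points $x$, and their packets at $v$ are nonempty. So $m_v(\Pi_x)\neq0$ for all $x$ once $K_v$ is small enough.
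\end{proof}

\subsection{Freeness}

In this subsection, $d(\rV)=0$ and we prove Theorem \ref{th:main}(2). Put $W=e_SH$. For $v\in S$, let $K_v$ now be the maximal compact subgroup of \S\ref{ss:whittaker}, with the measure that gives $I_1$ volume $1$. Let $G_{\mathrm{sp}}$ be the product of the groups $G_v$ over the split places of $S$. By (D0) and (D1), $\mathrm U(\rV)(F^+)$ has no element of order $\ell$. So all arithmetic stabilizers have order prime to $\ell$, and this replaces neatness below.

\begin{lem}\label{le:rank}
The module $W$ is finite and free over $\sO$, and it has rank at most $m$ at each point of $\sfT$.
\end{lem}

\begin{proof}
By the multiplicity formula, the fiber of $H$ at $x$ is the sum of $m$ copies of $\bigotimes_{v\in S}\bigoplus_\pi\pi$, where $\pi$ runs over the packet of $\Pi_{x,v}$. A tempered packet has exactly one $\psi$-generic member \cite{Ato}, so Lemma \ref{le:e} gives the bound. In particular $W[1/\ell]$ is finite dimensional, so $W$ lies in the forms of one level.
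\end{proof}

For split $v\in S$, all minimally ramified liftings of $\bar r_v$ have the same inertial type. A lifting with the same semisimplified restriction to inertia has monodromy at least as large as theirs, with equality exactly when it is minimally ramified \cite[\S2.4.4]{CHT}. Let $\sigma_v$ be a lattice in the Schneider--Zink $K_v$-type of that inertial type (\cite{SZ}, \cite[Theorem~3.7]{Sho}). It follows that $\sigma_v$ occurs in $\Pi_{x,v}$ exactly when $x$ is minimally ramified at $v$, and then with multiplicity one. For inert $v\in S$, let $\sigma_v$ be trivial. Put $\sigma=\bigotimes\sigma_v$ and
\[
M=(\sigma^\vee\otimes H)_{K_S},\qquad M'=(\sigma\otimes H^\vee)_{K_S},\qquad W'=e'_SH^\vee,
\]
where $H^\vee$ is the smooth $\sO$-dual of $H$. The module $H^\vee$ is a space of forms of the dual weight, localized at the non-Eisenstein ideal attached to $\bar r^{\natural,\vee}(1-N)$. Both $H$ and $H^\vee$ are projective smooth $\sO[K_S]$-modules. So integration over $K_S$ identifies these coinvariants with the corresponding invariants, and it gives a perfect pairing $M\times M'\to\sO$.

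\begin{lem}\label{le:minimal}
The module $M$ is free of rank $m$ over the complete intersection $\sfR^\mnm$. It is spanned by the classes of $a\otimes gw$, with $a\in\sigma^\vee$, $g\in G_{\mathrm{sp}}$ and $w\in W$. Likewise $M'$ is spanned by the classes of $a'\otimes g'w'$, with $a'\in\sigma$, $g'\in G_{\mathrm{sp}}$ and $w'\in W'$.
\end{lem}

\begin{proof}
The module $M$ is a space of forms with coefficients $L_\xi\otimes\sigma^\vee$. It has rank $m$ at the points of $\sfR^\mnm$ and rank $0$ at the other points, and it is nonzero by Proposition \ref{pr:R}. All the local conditions defining $\sfR^\mnm$ are formally smooth, of the dimensions required in \cite[\S3.6]{LTXZZ}. The patching argument there uses rigidity only to ensure this, so it applies to $M$ and proves the first assertion.

The module $H^\vee/\lambda$ embeds into a sum of copies of a non-Eisenstein part of $\cA$, equivariantly at the places of $S$. For split $v\in S$, the smooth dual of $H/(\lambda H+\sO[G_v]e_vH)$ is a $G_v$-submodule of $H^\vee/\lambda$ killed by $e'_v$. It is zero by Section \ref{s:ihara}. Nakayama's lemma at each level gives $H=\sO[G_v]e_vH$. For inert $v\in S$, Theorem \ref{th:ihara}(2) shows in the same way that $e_vH\to H_{K_v}$ is surjective. Operators at different places commute, so these statements combine to give the assertion for $M$. The proof for $M'$ is symmetric.
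\end{proof}

By Theorem \ref{th:main}(1), we can fix an isomorphism $\Hom_\sO(\sfT,\sO)\simeq\sfT$ of $\sfT$-modules. The pairings above then become $\sfT$-bilinear pairings $(\ ,\ )\colon H\times H^\vee\to\sfT$ and $[\ ,\ ]\colon M\times M'\to\sfT$. Let $I$ be the kernel of $\sfT\to\sfR^\mnm$.

\begin{lem}\label{le:factor}
There are elements $c(a,g;a',g')\in\sfT[I]$ such that, for all $w\in W$ and $w'\in W'$,
\begin{equation}\label{eq:factor}
[a\otimes gw,\,a'\otimes g'w']=c(a,g;a',g')\,(w,w').
\end{equation}
At a point of $\sfR^\mnm$, the matrix $c$, with rows $(a,g)$ and columns $(a',g')$, has rank at most one.
\end{lem}

\begin{proof}
The left side of \eqref{eq:factor} is $(Cw,w')$, where
\[
C=\int_{K_S}\langle a,\kappa a'\rangle\,e_Sg'^{-1}\kappa^{-1}ge_S\,d\kappa .
\]
This operator is the product of a factor at the split places and one factor for each inert place. We show that each factor acts through $\sfT$.

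Let $v$ be split. By \cite{Hel,HM}, there is a representation of $G_v$ over the lifting ring of $\bar r_v$, with residue field extended to $\kb$, whose Whittaker module is free of rank one and whose fiber at $x$ has $\Pi_{x,v}$ as a quotient. By Lemma \ref{le:e}(1), for $\gamma\in G_v$ the scalar by which $e_v\gamma e_v$ acts on $e_v\Pi_{x,v}$ is the value at $x$ of one element of that ring. These scalars also define an element of $\sfT[1/\ell]$, which lies in $\sfT$ by faithful flatness.

The integral is a finite $\sO$-linear combination of products of such operators, so the split factor is an element of $\sfT$. Its values at $x$ are values of the pairing between the $\sigma$-multiplicity space of $\bigotimes\Pi_{x,v}$ and its dual. They form a matrix of rank at most one, which is zero unless $x$ is minimally ramified at all split places of $S$.

Let $v$ be inert, and put $q=\|v\|$. The universal deformation is tame at $v$. In the notation of \cite[\S3.3]{LTXZZ}, it is given by matrices $A,B$ over $\sfT$ with $B\,{}^t\!A^{-1}B^{-1}=A^q$. Let $D_v\in\sfT$ be the determinant of the endomorphism
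\[
Y\mapsto Y(A^{-1}+A^{-2}+\dots+A^{-q})+B\,{}^tY\!B^{-1}
\]
of $\mathrm M_N(\sfT)$. This endomorphism kills $A-1$. So $D_v(x)=0$ if $x$ is ramified at $v$. In that case the packet has no spherical member, and the factor of $C$ at $v$ is zero as well. If $x$ is unramified at $v$, then $D_v(x)=\det(q-\ad\phi_q)=q^{N^2}L(1,\pi,\Ad)^{-1}$, where $\pi$ is the spherical member of the packet. By Lemma \ref{le:adjoint}, $\pi$ is the unique member with $e_v\pi\neq0$, and the factor of $C$ at $v$ acts on $W$ as a fixed power of $p$ times $D_v$.

Let $c$ be the product of these elements of $\sfT$. It vanishes at every point that is not a point of $\sfR^\mnm$. As $\sfT$ is reduced and flat over $\sO$, we have $cI=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(2)]
The ideal $\sfT[I]\simeq\Hom_\sO(\sfR^\mnm,\sO)$ is free of rank one over the Gorenstein ring $\sfR^\mnm$. Let $\delta$ be a generator, and write $[\ ,\ ]=\delta[\ ,\ ]_0$ and $c=\delta c_0$, with $[\ ,\ ]_0$ and $c_0$ valued in $\sfR^\mnm$. Since $M'=\Hom_\sO(M,\sO)$, Lemma \ref{le:minimal} shows that $[\ ,\ ]_0$ is a perfect pairing of free $\sfR^\mnm$-modules of rank $m$. The element $\delta$ is nonzero at the points of $\sfR^\mnm$, because $\sfT[1/\ell]$ is a product of fields. So the $2\times2$ minors of $c_0$ vanish at such a point, and hence modulo the maximal ideal.

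Divide \eqref{eq:factor} by $\delta$ and reduce modulo the maximal ideal. By Lemma \ref{le:minimal}, the matrix on the left has rank $m$ over $k$. The matrix on the right is the Kronecker product of a matrix of rank at most one with the matrix of the $(w,w')$. The latter therefore has rank at least $m$. So there are $w_1,\dots,w_m\in W$ and $w'_1,\dots,w'_m\in W'$ such that the matrix of the $(w_i,w'_j)$ is invertible over $\sfT$.

It follows that the $w_i$ span a free direct summand of $W$ of rank $m$. By Lemma \ref{le:rank}, a complement is torsion free over $\sO$ and has rank zero at every point, so it is zero. Thus $W\simeq\sfT^m$.
\end{proof}

\end{document}
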